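\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}

\title[Cubic NLS at the probabilistic threshold]{Almost sure well-posedness for the cubic nonlinear Schr\"odinger equation at the probabilistic threshold on $\T^d$, $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

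\begin{abstract}
We construct local solutions of the gauged cubic Schr\"odinger equation on $\T^d$, $d\ge3$, for Gaussian data with coefficients $|k|^{-(d-1)/2}(\log|k|)^{-A}$, $A$ large. These data lie in the probabilistically critical space $H^{-1/2}$ and in no smoother Sobolev space. Every regularization of the data by Fourier multipliers leads to the same solution. We also show that this fails for $A<1/2$. On the scale of powers, the decay exponent $(d-1)/2$ is therefore the exact threshold.
\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge3$ and $\rho=\pm1$, and give $\T^d=(\R/2\pi\Z)^d$ its normalized measure. Our subject is the problem
\begin{equation}\label{nls}
iu_t+\Delta u=\rho|u|^2u,\qquad u(0)=\phi^\omega=\sum_{k\in\Z^d}c_kg_k(\omega)e^{ik\cdot x},
\end{equation}
where the $g_k$ are independent standard complex Gaussians. The model coefficients are
\begin{equation}\label{power}
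c_k=\la k\ra^{-(d-1-\alpha)}.
\end{equation}

\begin{remark}
Let $s_c=\frac d2-1$ be the scaling exponent. Under \eqref{power}, $\phi^\omega\in H^s$ almost surely if and only if $s<s_c-\alpha$. The data are thus super-critical for $\alpha\ge0$, and $\alpha=\frac{d-1}2$ corresponds to regularity $-\frac12$.
\end{remark}

For smooth data, multiplication by $\exp(2i\rho t\|u(0)\|_{L^2}^2)$ turns \eqref{nls} into the gauged equation
\begin{equation}\label{gnls}
iu_t+\Delta u=\rho\N(u),\qquad \N(u)=\Big(|u|^2-2\int_{\T^d}|u|^2\Big)u.
\end{equation}

The random data theory goes back to Bourgain \cite{Bo} and Burq--Tzvetkov \cite{BT}. Following the work of Nahmod--Staffilani \cite{NS} on the quintic equation, Yue \cite{Yue} solved \eqref{gnls} with the data \eqref{power} for $0\le\alpha<s_r(d)$, where $s_r(3)=\frac17$, $s_r(4)=\frac4{19}$ and $s_r(d)=\frac14$ for $d\ge5$. His solution lies in $e^{it\Delta}\phi^\omega+X^s$ for $s_c\le s<s_c+s_r(d)-\alpha$, where $X^s$ is the atomic space of \cite{HTT}.

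The best result known to us is due to Deng--Nahmod--Yue \cite{DNY2}. Their theory of random tensors gives convergence of the canonical approximations for all $\alpha<\frac{d-1}2$, that is, strictly above the probabilistic scaling exponent $-\frac12$. They conjecture divergence below that exponent. Recent work treats non-algebraic powers near $s_c$ \cite{Luo}, and passes the probabilistic scaling for radial data on a ball \cite{BCST}. Notions of probabilistic ill-posedness are discussed in \cite{OT}.

Here we reach the critical space $H^{-1/2}(\T^d)$, and we show that one cannot go further, in the following sense.

\begin{definition}\label{def}
A \emph{regularization} is a sequence of deterministic, finitely supported multipliers $m^j:\Z^d\to[0,1]$ tending to $1$ pointwise. Let $u^j$ be the maximal smooth solution of \eqref{gnls} with data $\sum m^j_kc_kg_ke^{ik\cdot x}$. We call \eqref{gnls} \emph{well-posed in $H^s$ on $\Omega'\times[0,\delta]$} if there is a random $u\in C([0,\delta];H^s)$, defined on the event $\Omega'$, with the following properties. For every regularization, $u^j\to u$ in this space in probability on $\Omega'$. For $m^j=\mathbf 1_{|k|\le2^j}$ the convergence is almost sure. A solution that ceases to exist by time $\delta$ is regarded as being at infinite distance from $u$.
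\end{definition}

\begin{thm}[Main Theorem]\label{main}
Let $d\ge3$ and $\rho=\pm1$. In each case below there is $\theta>0$ such that the statement holds for all small $\delta>0$.
\begin{enumerate}
\item[(i)] Suppose $|c_k|\lesssim\la k\ra^{-\frac{d-1}2}\log^{-A}(2+|k|)$ with $A\ge5d+30$. Then \eqref{gnls} is well-posed in $H^{-1/2}$ on $\Omega_\delta\times[0,\delta]$, where $\PP(\Omega_\delta^c)\le e^{-\theta\log^3(1/\delta)}$.
\item[(ii)] Suppose $|c_k|\lesssim\la k\ra^{-(d-1-\alpha)}$ with $\alpha<\frac{d-1}2$, and let $s<s_c-\alpha$. Then \eqref{gnls} is well-posed in $H^s$ on $\Omega_\delta\times[0,\delta]$, where $\PP(\Omega_\delta^c)\le e^{-\delta^{-\theta}}$.
\item[(iii)] Suppose in (ii) that $\alpha<s_c$, and let $s'<s_c+\frac12-\alpha$. Then $\Omega_\delta$ can be chosen so that $u$ is a continuous distributional solution in $e^{it\Delta}\phi^\omega+X^{s'}([0,\delta])$. If $s'>s_c$, it is the only solution in this class.
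\end{enumerate}
\end{thm}

\begin{thm}\label{ill}
Let $d\ge3$, $\rho=\pm1$ and $|c_k|\gtrsim\la k\ra^{-\frac{d-1}2}\log^{-A}(2+|k|)$ with $A<\frac12$. There are a regularization, random times $0<t_j\le1/j$ and a constant $\theta_0<1$ such that, almost surely, $u^j$ exists on $[0,t_j]$ for large $j$ and
\[
\limsup_{j\to\infty}|\widehat{u^j}(t_j,k)|\le\theta_0|\widehat{\phi^\omega}(k)|\qquad\text{for every }k.
\]
If $\rho=1$ one can take $\theta_0=0$. In particular, almost surely no subsequence of $u^j$ converges in $C([0,\delta];\mathcal D')$ for any $\delta>0$, even after multiplication by time-dependent phases.
\end{thm}

Thus the data \eqref{power} are almost surely locally well-posed in the sense of Definition \ref{def} \emph{if and only if} $\alpha<\frac{d-1}2$.

\begin{remark}
Part (i) lies outside the range of \cite{DNY2}. Part (ii) has the same range as \cite{DNY2}, but allows arbitrary multipliers. Part (iii) replaces $s_r(d)$ by $\frac12$ in every dimension. The first Picard iterate gains no more than this. Indeed, its coefficient at $(1,n)$ contains a resonant multiple of $t\,c_{(0,n)}g_{e_1}\bar g_0g_{(0,n)}$, orthogonal to the other terms. So for \eqref{power} its mean square norm in $H^{s_c+1/2-\alpha}$ is infinite.
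\end{remark}

\begin{remark}
We leave open the range $\frac12\le A<5d+30$. The multipliers in Theorem \ref{ill} are not radial. That theorem therefore does not settle the conjecture of \cite{DNY2}, which concerns spherical truncations, or the Gibbs measure problem on $\T^3$.
\end{remark}

The proof of Theorem \ref{main} uses no expansion of the solution. If the linearized nonlinearity is a small operator on $L^2$, then the solution is a Lipschitz function of the $g_k$. Conversely, if the solution is Lipschitz, then Gaussian concentration compares that operator with one built from two independent white noises, which is small. We close this circle by a continuity argument.

Several ingredients are borrowed. Replacing diagrams by derivatives in the noise is an idea from the parabolic theory \cite{LOTT,CM}. Conditioning on low frequencies comes from \cite{Br1,DNY1}. Lemma \ref{op} is a version with logarithmic loss of the random tensor bounds of \cite{DNY2}, proved through the noncommutative Khintchine inequality as in \cite{Br2}.

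Theorem \ref{ill} uses the fact that $\sum|c_k|^2$ diverges on the hyperplanes $k_1=a$. Remote modes on such a hyperplane act on the low modes like a one-dimensional fluid of arbitrarily large density.

\subsection*{Outline of the paper}
Section 2 contains the probabilistic continuity argument. Sections 3 and 4 supply function spaces and lattice counting. The a priori estimate is proved in Section 5, Theorem \ref{main} in Section 6, and Theorem \ref{ill} in Section 7.

\section{Probabilistic set up}

Gaussian vectors are standard and complex, and derivatives are real-linear. We write $g'$ for an independent copy of $g$, and $\E'$ for expectation in $g'$. The first lemma is the Maurey--Pisier argument \cite{Pi1} with an error term.

\begin{lem}\label{MP}
Let $f$ be a bounded, locally Lipschitz, a.e.\ differentiable map from $\mathbb C^n$ to a normed space. Suppose $\|Df(g)g'\|\le N_g(g')+R(g,g')$, where $N_g$ is a seminorm with $\E'N_g(g')^2\le\varepsilon^2$, and $R\ge0$. Then
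\[
\PP(\|f-\E f\|>t)\lesssim e^{-ct^2/\varepsilon^2}+t^{-1}\E R.
\]
\end{lem}
\begin{proof}
Put $g_\vartheta=g\cos\vartheta+g'\sin\vartheta$. Then $(g_\vartheta,\dot g_\vartheta)$ has the law of $(g,g')$, and
\[
\|f(g)-\E f\|\le\E'\int_0^{\pi/2}\|Df(g_\vartheta)\dot g_\vartheta\|\,d\vartheta.
\]
By equivalence of Gaussian moments, the contribution of $N$ has $L^q$ norm $O(\sqrt q\,\varepsilon)$ for all $q\ge2$. The contribution of $R$ has mean $O(\E R)$. Apply Markov's inequality to each.
\end{proof}

A \emph{flattening} of a tensor $T_{kk'ab}$ will mean one of the four matrices in which $k$ is a row index, $k'$ is a column index, and each of $a,b$ is assigned to one side. Let $S^q$ denote the Schatten class. Two applications of the noncommutative Khintchine inequality \cite[\S9.8]{Pi2} give, for $q\ge2$,
\begin{equation}\label{NCK}
\Big(\E\Big\|\sum_{a,b}T_{kk'ab}\,g_ag'_b\Big\|_{S^q}^q\Big)^{1/q}\le Cq\max_{\text{flattenings}}\|T\|_{S^q}.
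\end{equation}

For $0\le r\le1$ and a large number $K$, set
\[
h_\ell=(\ell+2)2^{r\ell},\qquad K_\ell=Kh_\ell.
\]
Note that $h_{\ell+\ell'}\le h_\ell h_{\ell'}$. Split a finite Gaussian vector $g$ into blocks numbered $0,\dots,n$. Let $\E_\ell$ and $\PP_\ell$ integrate over the blocks $g_{\ge\ell}$, with $g_{<\ell}$ frozen.

\begin{prop}\label{boot}
Let $\Phi_i$ be finitely many smooth maps of $g$ into normed spaces, with $\Phi_i(0)=0$. Each has a level $\ell_i\in\{0,\dots,n\}$, and at most $K_\ell$ of them have level $\ell$. Put
\[
F=\max_i\|\Phi_i\|,\qquad \varepsilon_i^\ell(g)=\big(\E'\|D\Phi_i(g)g'_{\ge\ell}\|^2\big)^{1/2}.
\]
Assume the following.
\begin{enumerate}
\item[(a)] On $\{F\le1\}$ we have $\varepsilon_i^\ell\le K_\ell^{-4}$ for all $\ell\ge\ell_i$.
\item[(b)] On $\{F\le1\}$ we have $\varepsilon_i^0\le\exp K_{\ell_i}$.
\item[(c)] Let $\chi=\varphi(F)$, where $\varphi:\R\to[0,1]$ is Lipschitz and vanishes on $[1,\infty)$. For $0<\kappa\le1$, under the law of $\kappa g$, almost surely
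\[
\|\E_\ell(\chi\Phi_i)\|\le\tfrac1{16}+e^{K_\ell}\,\E_\ell|\nabla\chi|\qquad(\ell=\ell_i).
\]
\end{enumerate}
If $K$ exceeds an absolute constant, then $\PP(F>\frac12)\le e^{-K^3}$.
\end{prop}
\begin{proof}
Work under the law of $\kappa g$; Lemma \ref{MP} applies uniformly in $\kappa\le1$. Let $a_\ell=1-\frac1{\ell+2}$ and $\theta_\ell=a_{\ell+1}-a_\ell\ge K_\ell^{-2}$. We prove by downward induction on $\ell$ that, almost surely,
\begin{equation}\label{claim}
\PP_\ell\big(F\le a_\ell,\ \|\Phi_i\|>\tfrac14\big)\le e^{-K_\ell^3}\qquad\text{whenever }\ell_i=\ell.
\end{equation}

Let $F_\ell=\min(\max(F,\frac14),a_{\ell+1})$ and $\pi_\ell=e^{-K_\ell^3-4K_\ell}$. Almost everywhere, $\nabla F_\ell$ either vanishes or equals $\nabla\|\Phi_i\|$ for some $i$ with $\frac14<\|\Phi_i\|=F<a_{\ell+1}$. If $\ell_i\le\ell$, then (a) and (b) give $|\nabla_{\ge\ell}F_\ell|\lesssim K_\ell^{-4}$ and $|\nabla F_\ell|\lesssim e^{K_\ell}$. By (b) and the induction hypothesis, the indices with $\ell_i>\ell$ contribute to $\E_\ell|\nabla F_\ell|$ at most
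\[
C\sum_{j>\ell}K_je^{K_j-K_j^3}\le K_\ell^{-3}\pi_\ell.
\]
Here we used $K_j^3-K_\ell^3\ge KK_j^2$. Lemma \ref{MP} now yields
\begin{equation}\label{conc}
\PP_\ell\big(|F_\ell-\E_\ell F_\ell|>\theta_\ell/4\big)\le\pi_\ell.
\end{equation}

If $\E_\ell F_\ell>a_\ell+\theta_\ell/4$, then $\PP_\ell(F\le a_\ell)\le\pi_\ell$ and \eqref{claim} holds. Otherwise $\PP_\ell(F>a_\ell+\theta_\ell/2)\le\pi_\ell$. In that case let $\varphi$ equal $1$ up to $a_\ell+\theta_\ell/2$, equal $0$ from $a_{\ell+1}$ on, and be linear in between. The gradient bounds above give $\E_\ell|\nabla\chi|\lesssim K_\ell^2e^{K_\ell}\pi_\ell$. So $\|\E_\ell(\chi\Phi_i)\|\le\frac18$ by (c). Apply Lemma \ref{MP} to $\chi\Phi_i$ with $t=\frac18$, placing the derivative of $\chi$ in $R$. This proves \eqref{claim}.

It follows that $\PP(\frac14<F\le\frac12)\le\sum K_\ell e^{-K_\ell^3}<\frac12$ for every $\kappa$. Since $\theta_\ell/4=\frac1{24}$ for $\ell=0$, this and \eqref{conc} exclude $\E F_0=\frac38$. But $\E F_0$ is continuous in $\kappa$ and equals $\frac14$ at $\kappa=0$. Hence $\E F_0<\frac38$ at $\kappa=1$, and \eqref{conc} finishes the proof.
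\end{proof}

\section{Function spaces}

Let $S_0=\{|k|\le1\}$ and $S_l=\{2^{l-1}<|k|\le2^l\}$ in $\Z^d$, and let $P_l$ be the projection to the frequencies $S_l$. We take functions to be $2\pi$-periodic in time and write
\[
u=\sum_{k\in\Z^d,\,\lambda\in\Z}\tilde u(k,\lambda)e^{ik\cdot x-i|k|^2t+i\lambda t}.
\]
With $\varpi(\lambda)=\la\lambda\ra^{1/2}\log^2(e+|\lambda|)$, define
\[
\|u\|_X=\|\varpi\tilde u\|_{\ell^2},\qquad\|u\|_Y=\|\varpi\la\lambda\ra^{-1}\tilde u\|_{\ell^2}.
\]
Since $\sum\varpi^{-2}<\infty$, we have $X\subset C_tL^2_x$. Also $L^2_{t,x}\subset Y$. Fix $\eta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
\[
\mathcal If=-i\eta(t)\int_0^te^{i(t-t')\Delta}f(t')\,dt'\qquad(|t|\le\pi).
\]
Integrating term by term and using Cauchy--Schwarz shows that $\mathcal I:Y\to X$ is bounded. The embedding $B^{1/2}_{2,1}\subset U^2$ (see \cite{HHK}), applied to each $k$, shows that $\|\la\nabla\ra^su\|_X$ controls the atomic norm $X^s([0,1])$.

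The white noise of the Hilbert space $X$ is
\[
W=\sum_k\xi_k(t)e^{ik\cdot x-i|k|^2t},\qquad\xi_k(t)=\sum_\lambda\frac{g_{k,\lambda}}{\varpi(\lambda)}e^{i\lambda t}.
\]
For $v$ with frequencies in $S_l$, put $\|v\|_\circ=2^{-dl/2}\|v\|_{L^\infty_{t,x}}+\sup_{t,k}|\hat v(t,k)|$. The part of $\xi_k$ with $\la\lambda\ra\sim2^i$ has variance $O((i+1)^{-4})$. A Gaussian trigonometric polynomial of degree $R$ and variance one has supremum $O(\sqrt{\log R})$ in mean square. Summing over $i$, we find that $\xi_k$ is continuous and
\begin{equation}\label{circ}
(\E\|P_lW\|_\circ^2)^{1/2}\lesssim l+2.
\end{equation}

\begin{lem}\label{dom}
Let $N$ be a continuous seminorm on $C_tL^2_x$ that depends on finitely many spatial frequencies. For every real-linear $T:\mathbb C^n\to X$,
\[
\E N(Tg)^2\le\|T\|^2\,\E N(W)^2.
\]
In particular $N(v)\lesssim\|v\|_X(\E N(W)^2)^{1/2}$.
\end{lem}
\begin{proof}
Assume $\|T\|=1$. The covariance of $Tg$ is at most that of $W$. So $W$ has the law of $Tg$ plus an independent centered Gaussian, and Jensen's inequality applies. For the last claim take $T$ of rank one.
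\end{proof}

\section{Auxiliary lemmata and notations}

We need counting estimates without the usual loss $R^\epsilon$. Cubes may have any center.

\begin{lem}\label{count}
Let $Q_1,Q_2\subset\R^d$ be cubes of sides $R_1,R_2\ge1$, let $\mu\in\R$ and $\varepsilon\in\{0,\pm1\}$. The number of pairs of nonzero $m,n\in\Z^d$ with $m\cdot n=\mu$, $m\in Q_1$ and $n+\varepsilon m\in Q_2$ is $O((R_1R_2)^{d-1})$.
\end{lem}
\begin{proof}
Suppose first that $R_1\le R_2$. Fix $m$, and let $m^*$ be the primitive vector in its direction. Then $n+\varepsilon m$ lies on a hyperplane whose lattice has covolume $|m^*|$. The number of its lattice points in $Q_2$ is $O(R_2^{d-1}/|m^*|+R_2^{d-2})$. Indeed, if these points span the hyperplane, triangulate their convex hull and compare volumes. Otherwise they lie in an affine space of dimension $d-2$. Since $d\ge3$,
\[
\sum_{0\ne m\in Q_1}\frac1{|m^*|}\lesssim R_1^{d-1}+\sum_{0<|m^*|\le R_1}\frac{R_1}{|m^*|^2}\lesssim R_1^{d-1}.
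\]
The total is $O((R_1R_2)^{d-1}+R_1^dR_2^{d-2})$, as required. By symmetry the case $\varepsilon=0$ is now complete.

Applying that case to $(x-x')\cdot(x+x')=0$ shows that a cube of side $R$ contains $O(R^{2d-2})$ lattice pairs with $|x|=|x'|$. If $\varepsilon=\pm1$, put $x=n-\varepsilon m$ and $y=n+\varepsilon m$, so that $|y|^2-|x|^2=4\varepsilon\mu$. When $R_1>R_2$, these points lie in cubes of sides $3R_1$ and $R_2$. Cauchy--Schwarz over the values of $|x|^2$ gives the bound.
\end{proof}

For $k=k_1-k_2+k_3$ write
\[
\Theta=|k|^2-|k_1|^2+|k_2|^2-|k_3|^2=2(k_1-k_2)\cdot(k_3-k_2).
\]

\begin{lem}\label{flat}
Rename $k_1,k_2,k_3$, in any order, as $a,b,k'$. Let $T$ be the indicator of the conditions
\[
k=k_1-k_2+k_3,\quad k_2\ne k_1,k_3,\quad\Theta=\mu,\quad|a|\le R_1,\quad|a\pm b|\le R_2,
\]
with the sign $+$ exactly when $k'=k_2$. Every flattening of $T$ has operator norm $O((R_1R_2)^{(d-1)/2})$. The same holds for any tensor dominated by $T$ entrywise.
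\end{lem}
\begin{proof}
We use Schur's test. The four frequencies form a parallelogram with nonzero sides $m=k_1-k_2$ and $n=k_3-k_2$. Any three vertices determine the fourth.

Fix $k$ or $k'$. If $k'\ne k_2$, then $a-b$ is a side, say $\pm m$, and $a$ differs from the fixed vertex by $\pm(n+\varepsilon m)$. If $k'=k_2$, then $a$ differs from the fixed vertex by a side, and $a+b$ differs from twice that vertex by $\pm(m+n)$. In both cases Lemma \ref{count} leaves $O((R_1R_2)^{d-1})$ choices. This handles the flattenings with $a,b$ on the same side.

If two vertices are fixed, a third lies on a hyperplane or a sphere. So there are $O(R_2^{d-1})$ choices when $a$ and one of $k,k'$ are fixed, and $O(R_1^{d-1})$ choices when $b$ and one of $k,k'$ are fixed. This handles the other two flattenings.
\end{proof}

\section{Estimate for the nonlinear term}

Fix $\beta\ge\frac{d-1}2$, put $p=3\beta+8$, and fix $0\le r\le(6p+20)^{-1}$. Set
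\[
\sigma_l=2^{-\beta l}h_l^{-3p-10},\qquad\|c\|_\sigma=\sup_l\sup_{k\in S_l}\frac{|c_k|}{\sigma_l},\qquad\Lambda=\Big\lfloor\frac{\log_2(1/\delta)}{8d}\Big\rfloor,\qquad K=h_\Lambda.
\]
For small $\delta$ the number $K$ is large and $K^{3p+10}\le\delta^{-1/4}$. Let $\zeta=\mathbf 1_{[0,\delta]}(t)$.

We regard $\N$ as the trilinear form whose $k$-th Fourier coefficient is
\begin{equation}\label{tri}
\sum_{\substack{k_1-k_2+k_3=k\\k_2\ne k_1,k_3}}\hat v_1(k_1)\overline{\hat v_2(k_2)}\hat v_3(k_3)\ -\ \hat v_1(k)\overline{\hat v_2(k)}\hat v_3(k).
\end{equation}
Let $\mathcal A_l(v_1,v_2)v_3$ be $\zeta$ times the part of the sum with $k_1-k_2\in S_l$. Let $\mathcal B_l(v_1,v_3)v_2$ be $\zeta$ times the part of the sum with $k_1+k_3\in S_l$. Put
\[
L_l(v,v')=\big(\mathcal A_l(v,v'),\ \mathcal A_l(v',v),\ \mathcal B_l(v,v')\big),
\]
normed by the sum of the three operator norms from $X$ to $Y$. At each time these trilinear expressions are bounded on $L^2_x$ by $C2^{dl}$. Hence
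\begin{equation}\label{crude}
\|L_l(v,v')\|\lesssim\delta^{1/2}2^{dl}\|v\|_{L^\infty_tL^2_x}\|v'\|_{L^\infty_tL^2_x}.
\end{equation}

\begin{lem}\label{op}
If $W'$ is an independent copy of $W$, then
\[
(\E\|L_l(P_jW,W')\|^2)^{1/2}\lesssim\min\big\{\delta^{1/2}2^{2d(l+j)},\ (l+j+2)^52^{(l+j)(d-1)/2}\big\}.
\]
\end{lem}
\begin{proof}
Only frequencies of $W'$ up to $2^l+2^j$ enter. So \eqref{crude} gives the first bound. For the second, let $M=2^{8d(l+j+1)}$.

\step1 Restrict the output, and then the input, to modulations $|\lambda|\le M$. Then replace $\zeta$ by its Fourier sum of degree $M$, which differs from it by $O(M^{-1/2})$ in $L^2$. By the fixed-time bound, these changes cost $O(2^{2d(l+j)}M^{-1/4})=O(1)$ in mean square. We have
\[
\sum_{|\mu|\le M}|\hat\zeta(\mu)|\lesssim\log M,\qquad\sum_{|\lambda|\le M}\frac{\varpi(\lambda)^2}{\la\lambda\ra^2}\lesssim\log^5M,\qquad\sum_\lambda\varpi(\lambda)^{-2}\lesssim1.
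\]
By Cauchy--Schwarz in the two modulations, the remaining operator has mean square norm at most $C(\log M)^{7/2}\max_{|\nu|\le3M}(\E\|G^\nu\|^2)^{1/2}$. Here $G^\nu$ is the matrix on $\ell^2(\Z^d)$ given by
\[
G^\nu_{kk'}=\sum_{a,b}\widehat{\xi_a^\pm\xi_b'^\pm}(\nu-\Theta).
\]
The indices $a,b$ are the frequencies of $P_jW$ and $W'$, subject to the constraints of the operator, and $\xi^+=\xi$, $\xi^-=\bar\xi$.

The $\mu$-th Fourier coefficient of $\xi_a^\pm\xi_b'^\pm$ has second moment $O(\la\mu\ra^{-1})$, hence fourth moment $O(\la\mu\ra^{-2})$. Its supremum over $|\mu|>3M$ is therefore $O(M^{-1/4})$ in mean square. Each pair $(a,b)$ contributes at most one entry to each row and column. So we may discard the terms with $|\Theta|>6M$ at a cost $O(1)$.

\step2 We reduce to finitely many matrices, by an argument of the kind used in \cite{DNY1,DNY2}. Partition the input frequencies into cubes $c+Q$ of side $2^l$. By almost orthogonality, $\|G^\nu\|$ is at most a constant times the largest norm of its restriction to one cube. We claim that, up to translation of the indices, there are at most $M^C$ different restrictions.

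It suffices to consider $|c|>2M$. For $\mathcal B_l$ the restriction then vanishes, since $\Theta>6M$. For $\mathcal A_l$ the condition $k_2\ne k_3$ is automatic, and the restriction depends on $c$ only through the set
\[
\{(m,m\cdot c):\ |m|\le2^l,\ |m\cdot c|\le4M\}\subset\Z^{d+1}.
\]
This set is the intersection of its linear span with the fixed finite set $\{(m,\mu):|m|\le2^l,|\mu|\le4M\}$. The span is determined by at most $d$ points of that finite set. The claim follows.

\step3 Apply \eqref{NCK} with $q=\log M$ to each restriction. The Gaussians are indexed by $(a,\lambda_1)$ and $(b,\lambda_2)$. For fixed $\lambda_1,\lambda_2$ the tensor is dominated by $\varpi(\lambda_1)^{-1}\varpi(\lambda_2)^{-1}$ times a tensor from Lemma \ref{flat}. The norm of a block matrix is at most the $\ell^2$ sum of the norms of its blocks. Thus each flattening has operator norm $O(2^{(l+j)(d-1)/2})$. Its Hilbert--Schmidt norm is at most $M^C$, so its $S^q$ norm obeys the same bound as its operator norm. Taking the maximum of $M^C$ variables in $L^q$ costs a constant. The total loss is $(\log M)^{9/2}$.
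\end{proof}

\begin{prop}\label{apriori}
Let $c^1,\dots,c^{j_0}$ be finitely supported, let $c^0=0$, and suppose $\sum_j\|c^j-c^{j-1}\|_\sigma\le C_0$. Let $\delta\le\delta_0(d,\beta,r,C_0)$. With probability at least $1-e^{-K^3}$, the smooth solutions $u^j$ of \eqref{gnls} with coefficients $c^j$ exist on $[0,\delta]$, and for all $l$
\begin{equation}\label{A1}
\sum_j\|P_l(u^j-u^{j-1})\|_{L^\infty([0,\delta]\times\T^d)}\le2^{dl/2}\sigma_lK_l^{p+1}.
\end{equation}
If $\beta>d/2$, then on the same event $u^1-e^{it\Delta}u^1(0)$ has an extension $w$ with
\begin{equation}\label{A2}
\|P_lw\|_X\le2^{l(\frac{d-1}2-\beta)}K^{3p+2}\qquad\text{for all }l.
\end{equation}
\end{prop}

\begin{proof}
Let $\Pi$ project to $|k|\le2^n$, where $n$ is large. Until Step 6, $u^j$ denotes the solution of
\[
u^j=z^j+\rho\,\mathcal I\Pi\zeta\N(u^j),\qquad z^j=\sum_kc^j_kg_ke^{ik\cdot x-i|k|^2t}.
\]
By conservation of mass it exists for every $g=(g_k)_{|k|\le2^n}$, and it is smooth in $g$. Block $l$ of $g$ is $(g_k)_{k\in S_l}$. No constant below depends on $n$ or $j_0$.

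Define the seminorm
\[
\|v\|_*=\sum_{l\le n+1}h_l^{-2p-8}2^{-l(d-1)/2}\big(\E\|L_l(v,W')\|^2\big)^{1/2}.
\]
Use the first bound of Lemma \ref{op} when $l+j<\Lambda$. Use the second otherwise, noting that then $h_lh_j\ge K$. This gives
\begin{equation}\label{star}
(\E\|P_jW\|_*^2)^{1/2}\lesssim2^{j(d-1)/2}h_j^{2p+6}K^{-2p-1}.
\end{equation}

\step1 \emph{Translating the low frequencies.} For $y_1,\dots,y_n\in\R^d$, replace $g_k$, $k\in S_l$, by
\[
g_k\exp\Big(ik\cdot\sum_{\ell>l}2^{-\ell}h_\ell^{-2}y_\ell\Big).
\]
Let $a=(j,\gamma)$, where $\gamma=(\gamma_1,\dots,\gamma_n)$ and each $\gamma_\ell$ is a multi-index. Let $U^a$ and $Z^a$ be the coefficients of $y^\gamma$ in the Taylor series of $u^j-u^{j-1}$ and $z^j-z^{j-1}$. Then
\begin{equation}\label{sys}
U^a=Z^a+\rho\,\mathcal I\Pi\zeta\sum\N(U^{a_1},U^{a_2},U^{a_3}).
\end{equation}
The sum is over the triples whose $j$'s have maximum $j$ and whose $\gamma$'s add up to $\gamma$. Each triple thus occurs for only one $a$. Unless stated otherwise, indices are restricted to $|\gamma_\ell|\le J_\ell:=\lceil K_\ell\rceil$ for all $\ell$.

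\step2 \emph{The maps.} For each $l\le n+1$ consider the following quantities. The fourth is included only if $\beta>d/2$, and the fifth only if $l\le n$. Families carry the $\ell^1$ sum of the indicated norm.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c|c}
&\text{quantity}&\text{norm}&\tau_l&N_l\\\hline
1&(P_lU^a)_a&\circ&\sigma_lK_l^{p+1}&h_l\\
2&(P_lU^a)_a&*&h_l^{-2}K^{-p-1}&2^{l(d-1)/2}h_l^{2p+6}K^{-2p-1}\\
3&(L_l(U^a,U^b))_{a,b}&X\to Y&h_l^{-2}K^{-1}&2^{l(d-1)/2}h_l^{2p+8}K^{-p-1}\\
4&P_l(u^1-z^1)&X&2^{l(\frac{d-1}2-\beta)}K^{3p+2}&2^{l(d-1)/2}h_l^3K^{2p+2}\\
5&\sum_{k\in S_l}g_ke^{ik\cdot x}&L^2&2^{dl/2}K_l^5&
\end{array}
\]
The maps $\Phi_i$ of Proposition \ref{boot} are these quantities divided by $\tau_l$. In the first four rows,
\begin{equation}\label{tau}
\tau_l\ge\sigma_lN_lK_l^p.
\end{equation}
The level $\ell(l)$ is the largest $\ell\ge1$ with $2^\ell K_\ell^3\le2^l$, or $0$ if there is none. Then $2^{l-\ell(l)}\lesssim K_{\ell(l)}^3$, so at most $K_\ell$ maps have level $\ell$. Since $h_m^{3p+10}\lesssim2^m$, we also have
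\begin{equation}\label{loss}
\sigma_{\ell(l)}\lesssim2^{(\beta+1)(l-\ell(l))}\sigma_l\lesssim\sigma_lK_l^{p-5}.
\end{equation}

\step3 \emph{Consequences of $F\le1$.} Row 2 gives $\sum_a\|U^a\|_*\lesssim K^{-p-1}$. Consider the operators $X\to Y$ obtained by putting $U^a,U^b$ in two slots of $\zeta\N$. Row 3 controls the sum in \eqref{tri}, and row 1 controls the diagonal term. Summed over $a,b$, the norms of these operators are at most
\begin{equation}\label{small}
CK^{-1}+C\delta^{1/2}K^{2p+2}\lesssim K^{-1}.
\end{equation}

Let $D_{\ge\ell}$ be the derivative in $g_{\ge\ell}$. Since $\prod_\ell\exp(dh_\ell^{-2})<\infty$, we have $\sum_a\|D_{\ge\ell}Z^a\|_{\ell^2\to X}\lesssim\sigma_\ell$. Differentiate \eqref{sys} and absorb the nonlinear terms by \eqref{small}. This gives
\begin{equation}\label{lip}
\sum_a\|D_{\ge\ell}U^a\|_{\ell^2\to X}\lesssim\sigma_\ell.
\end{equation}

Next fix $\ell\ge1$. Let $\sum'$ run over indices with $1\le|\gamma_\ell|\le2J_\ell$, the other restrictions being unchanged. The corresponding $Z^a$ involve only $g_{<\ell}$, and $\sum'\|Z^a\|_X\lesssim|g_{<\ell}|$. In each term of \eqref{sys}, a factor with the largest $|\gamma_\ell|$ has $|\gamma_\ell|\ge1$, and the other two have $|\gamma_\ell|\le J_\ell$. Estimate the former in $X$ and apply \eqref{small} to the latter. Using row 5 we obtain
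\begin{equation}\label{energy}
{\sum}'\|U^a\|_X\lesssim|g_{<\ell}|\le(2^\ell K)^C.
\end{equation}

\step4 \emph{Hypotheses (a) and (b).} We claim that, in rows 1--4 and for every $\ell$,
\begin{equation}\label{eps}
\varepsilon_i^\ell\lesssim\sigma_\ell N_l/\tau_l\qquad\text{on }\{F\le1\}.
\end{equation}
By \eqref{lip} and Lemma \ref{dom}, we may replace $DU^ag'_{\ge\ell}$ by $t_aW$, where $\sum t_a\lesssim\sigma_\ell$. Rows 1 and 2 then follow from \eqref{circ} and \eqref{star}. Row 3 follows from the product rule and
\begin{equation}\label{LW}
(\E\|L_l(U^b,W)\|^2)^{1/2}\le2^{l(d-1)/2}h_l^{2p+8}\|U^b\|_*.
\end{equation}

For row 4 write $u=u^1$. Row 1 gives $\|u\|_{L^\infty}\lesssim K^{p+1}$. We must estimate in $Y$, for $w=\Pi W$,
\[
P_l\Big(V_1w+V_2\bar w-4\zeta u\,\mathrm{Re}\int\bar uw\Big),\qquad V_1=2\zeta\Big(|u|^2-\int|u|^2\Big),\quad V_2=\zeta u^2.
\]
The last term has mean square norm $O(\|u\|_{L^\infty}^2)$. Let $\hat V$ denote ordinary space-time Fourier coefficients. The second moment of each of the other two terms is at most
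\[
\sum_{m,\mu,\lambda}\frac{|\hat V(m,\mu)|^2}{\varpi(\lambda)^2}\sum_{k\in S_l}\frac{\varpi^2}{\la\cdot\ra^2}\big(\mu\pm\lambda+|k|^2\mp|k-m|^2\big).
\]
For $V_1$ only $m\ne0$ occurs. So along the lines in a suitable coordinate direction, the argument takes each value at most twice. The inner sum is therefore $O(2^{l(d-1)}h_l^5)$. This proves \eqref{eps}.

By \eqref{tau} and \eqref{loss}, $\varepsilon_i^\ell\le(\sigma_\ell/\sigma_{\ell_i})K_{\ell_i}^{-4}$. This implies (a), because $\sigma_\ell h_\ell^4$ decreases. It implies (b), because $\sigma_0/\sigma_\ell\le2^{C\ell}$. In row 5, $\varepsilon_i^\ell\lesssim K_l^{-5}\mathbf 1_{\ell\le l}$, which gives both.

\step5 \emph{Hypothesis (c).} Let $\Phi$ be one of the maps, with shell $l$ and level $\ell$. The substitution $g_k\mapsto e^{ik\cdot y}g_k$ changes $\Phi$ to $\mathsf T_y\Phi$, where $\mathsf T_y$ translates functions and conjugates operators by translation. The maps $\mathsf T_y$ are isometries, and $y\mapsto\mathsf T_y\Phi$ has frequencies in $S_l$. Thus $F$ and $\chi$ are invariant under this substitution. They are also invariant under $g\mapsto e^{i\vartheta}g$.

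If $\ell=0$, then $\E(\chi\Phi)=0$. For the components $\mathcal A_l$ this follows by averaging over $y$, because $k_1\ne k_2$. For all other components it follows by averaging over $\vartheta$.

Let $\ell\ge1$ and $J=J_\ell$. Let $\partial_\iota$ and $\partial'_\iota$, $1\le\iota\le d$, generate the translations of $g_{<\ell}$ and of $g_{\ge\ell}$ respectively. On $\{F\le1\}$ we claim that
\begin{equation}\label{jets}
\|\partial^\nu\Phi\|\le(2^\ell K)^C(4J2^\ell h_\ell^2)^{|\nu|}\qquad(|\nu|\le J).
\end{equation}
Indeed, $\partial^\nu U^a=(2^\ell h_\ell^2)^{|\nu|}\frac{(\gamma_\ell+\nu)!}{\gamma_\ell!}U^{a'}$, where $a'$ has $\gamma_\ell+\nu$ in place of $\gamma_\ell$. For $\nu\ne0$ this is controlled in $X$ by \eqref{energy}, and the same holds for $Z^a$. With the last claim of Lemma \ref{dom}, this settles rows 1, 2 and 4. In row 3 use the Leibniz rule. Apply \eqref{crude} when both factors are differentiated, and \eqref{LW} with Lemma \ref{dom} when only one is. In row 5, $\partial_\iota\Phi=0$.

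Let $\nabla_\iota$ generate $\mathsf T_y$. If $y\mapsto\mathsf T_yV$ has frequencies in $S_l$, then
\[
V=2^{-l}\sum_\iota\int_{\R^d}\psi_\iota(y)\,\mathsf T_{2^{-l}y}\nabla_\iota V\,dy
\]
for fixed Schwartz functions $\psi_\iota$. Hence $\|V\|\le C2^{-l}\max_\iota\|\nabla_\iota V\|$. Take $V=\E_\ell(\chi\partial^\nu\Phi)$. On $\chi\partial^\nu\Phi$ we have $\nabla_\iota=\partial_\iota+\partial'_\iota$. Also $\E_\ell\partial'_\iota=0$, by rotation invariance of the Gaussians. So
\[
\nabla_\iota V=\E_\ell(\chi\,\partial_\iota\partial^\nu\Phi)+\E_\ell\big((\partial_\iota\chi)\,\partial^\nu\Phi\big),\qquad|\partial_\iota\chi|\le2^\ell|g_{<\ell}||\nabla\chi|.
\]
Start from $\nu=0$ and iterate $J$ times, each time on the first term only. Since $2^l\ge2^\ell K^3h_\ell^3$, we have $C2^{-l}\cdot4J2^\ell h_\ell^2\le\frac12$. By \eqref{jets},
\[
\|\E_\ell(\chi\Phi)\|\le(2^\ell K)^C\big(2^{-J}+\E_\ell|\nabla\chi|\big).
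\]
As $J\ge K_\ell\ge K(\ell+2)$, this gives (c).

\step6 \emph{Removing $\Pi$.} By Proposition \ref{boot}, for each $n$ we have $F\le\frac12$ with probability at least $1-e^{-K^3}$. With at least the same probability this holds for infinitely many $n$. Fix $\ell$ so that all the data involve only $g_{<\ell}$. Then $\partial^\nu u^j=\partial_x^\nu u^j$, so \eqref{energy} bounds $u^j$ in $C_tH^d$ along these $n$. A subsequence converges in $C([0,\delta];H^{d-1})$ to a solution of \eqref{gnls}, which is smooth by persistence of regularity. Rows 1 and 4 pass to the limit and give \eqref{A1} and \eqref{A2}.
\end{proof}

\section{Proof of Theorem \ref{main}}

In case (i) take $\beta=\frac{d-1}2$, $r=0$ and $s=-\frac12$. Note that $3p+12\le5d+30$. In case (ii) take $\beta<d-1-\alpha$ close to $d-1-\alpha$, and then $r>0$ small. In both cases
\[
|c_k|\lesssim\sigma_lh_l^{-2}\quad(k\in S_l),\qquad s\le\beta-\tfrac d2,
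\]
and $2e^{-K^3}$ is below the stated bound for $\PP(\Omega_\delta^c)$.

Call a sequence $\mathcal S=(c^j)$ of finitely supported coefficients \emph{fast} if $\sum_j\|c^j-c\|_\sigma<\infty$. The dyadic truncations of $c$ are fast. Every regularization satisfies $\|m^jc-c\|_\sigma\to0$, so each of its subsequences has a fast subsequence.

Let $\Omega(\mathcal S)$ be the event that $u^j$ exists on $[0,\delta]$ for large $j$ and converges in $C([0,\delta];H^s)$. After dropping finitely many terms of a fast sequence, Proposition \ref{apriori} applies to each initial segment with $C_0=\|c\|_\sigma+2$. The events \eqref{A1} decrease as the segment grows, and on them $\sum_j\|u^j-u^{j-1}\|_{C_tH^s}\lesssim K^{p+1}$. Hence $\PP(\Omega(\mathcal S))\ge1-e^{-K^3}$.

We need one event for all sequences. Suitable tails of countably many fast sequences $\mathcal S_i$ can be interlaced into a fast sequence $\mathcal S$, and then $\Omega(\mathcal S)\subset\bigcap\Omega(\mathcal S_i)$. So $\PP(\Omega(\mathcal S))$ attains its infimum at some fast $\mathcal S_*$. Put $\Omega_\delta=\Omega(\mathcal S_*)$, and let $u$ be the limit there. Interlacing any fast sequence with $\mathcal S_*$ gives an event contained in $\Omega_\delta$ and of no smaller probability. Thus the solutions along every fast sequence converge to $u$ almost surely on $\Omega_\delta$. This proves (i) and (ii).

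For (iii) take also $\beta>\max(\frac d2,s'+\frac{d-1}2)$, and run the same argument in $C_tH^s\cap C_{t,x}$. Then $u$ is continuous and solves \eqref{gnls}. Apply \eqref{A2} to each dyadic truncation separately. It holds for infinitely many of them outside an event of probability $e^{-K^3}$, which we remove from $\Omega_\delta$. A weak limit gives $u-e^{it\Delta}\phi^\omega\in X^{s'}([0,\delta])$.

It remains to prove uniqueness for $s'>s_c$. Let $Y^0\supset X^0$ be the companion space of \cite{HTT}. For a cube $Q$ of side $R$, the Strichartz estimate \cite{BD} reads $\|P_Qv\|_{L^4}\lesssim_\epsilon R^{s_c/2+\epsilon}\|P_Qv\|_{Y^0}$. Decomposing $v$ into cubes, we get
\[
\|wv\|_{L^2(I\times\T^d)}\lesssim\|v\|_{Y^0}\sum_l2^{l(s_c/2+\epsilon)}\|P_lw\|_{L^4(I\times\T^d)}.
\]
For $w\in X^{s'}$ and small $\epsilon$ the sum converges, and it tends to $0$ with $|I|$. Also $e^{it\Delta}\phi^\omega$ is almost surely bounded, since $\alpha<s_c$. The $X^0$ norm of a Duhamel integral is bounded by testing its source against the unit ball of $Y^0$ \cite[Proposition 2.11]{HTT}. So if two solutions agree at the left end of $I$, their difference $v$ satisfies $\|v\|_{X^0(I)}\le o(1)\|v\|_{X^0(I)}$ as $|I|\to0$. Hence they coincide. \qed

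\section{Ill-posedness beyond the threshold}

We prove Theorem \ref{ill}. The gauge does not change $|\hat u(t,k)|$, so we work with \eqref{nls}. We may assume $c_k>0$ and $A\ge0$. Write $x=(x_1,x')$ and $d'=d-1$. For $v(t,x)$ and $\psi(t,x_1)$ consider
\begin{equation}\label{lim}
\begin{aligned}
iv_t+\Delta v&=\rho(|v|^2+2|\psi|^2)v,&v(0)&=f,\\
i\psi_t+\psi_{x_1x_1}&=2\rho(|\psi|^2+b)\psi,&\psi(0)&=\sqrt Me^{iax_1},
\end{aligned}
\qquad b=\int|v|^2dx'.
\end{equation}
Here $a\in\Z$, $M>0$ and $f$ is a trigonometric polynomial. Solutions stay smooth as long as they are bounded. They conserve both masses and the energy
\[
\int|\nabla v|^2+|\psi_{x_1}|^2+\rho\big(\tfrac12|v|^4+|\psi|^4+2|\psi|^2|v|^2\big).
\]

\subsection{High frequencies on a hyperplane}
Fix $2A<A'<1$. Define
\[
Z=\sum_{\substack{n\in\Z^{d'}\\N\le|n|\le N\exp(\log^{A'}N)}}z_ng_{(a,n)}e^{in\cdot x'-i|n|^2t},
\]
where $z_n$ is proportional to $|n|^{-d'/2}$ and $\sum z_n^2=1$. Then $z_n\sim|n|^{-d'/2}(\log N)^{-A'/2}$. So for fixed $a,M$ and large $N$,
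\begin{equation}\label{mult}
\sqrt Mz_n\le c_{(a,n)}.
\end{equation}

\begin{prop}\label{hartree}
Let $f$ be deterministic, and let \eqref{lim} have a smooth solution on $[0,T]$, $T\le1$. Put $u_0=v+\psi Z$. With probability tending to $1$ as $N\to\infty$, the solution $u$ of \eqref{nls} with data $u_0(0)$ exists on $[0,T]$, and $\|u-u_0\|_{C_tL^2}\le N^{-1/4}$.
\end{prop}

\begin{proof}
The function $w=u-u_0$ should solve
\[
iw_t+\Delta w=\mathcal Lw+\mathcal Q(w)+\mathcal E,\qquad w(0)=0.
\]
Here $\mathcal Lw=\rho(2|u_0|^2w+u_0^2\bar w)$, the term $\mathcal Q$ collects the quadratic and cubic parts, and $\mathcal E=\rho|u_0|^2u_0-(i\partial_t+\Delta)u_0$. Let $\mathsf S$ be the solution operator of $i\partial_t+\Delta-\mathcal L$ with zero data. We use the Bourgain spaces $\cX=X^{0,1/3}\cap C_tL^2$ and $\cY=X^{0,-1/3}$ on $[0,T]$.

Condition the Gaussians on the convex, translation invariant set
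\[
\mathcal C=\Big\{\int_{\T\times\T^{d'}}e^{|Z|^2/2}\le\log N\Big\}.
\]
Its probability is at least $1-2/\log N$. The conditioned measure satisfies the Gaussian Poincar\'e inequality \cite{BL}, and hence its $L^s$ versions for $2\le s<\infty$. Replace $v$ by $v(t,x_1,x'+\xi)$, with $\xi$ uniform on $\T^{d'}$ and independent of $g$. By translation invariance this does not affect the claim. We write $B\prec N^\mu$ if $\|B\|_{L^s(\xi,g)}\lesssim_{s,\epsilon}N^{\mu+\epsilon}$ for all $s<\infty$ and $\epsilon>0$.

\step1 \emph{Linear estimates.} Let $q=d+2$. For a cube $Q$ of side $R$, \cite{BD} gives $\|P_Qw\|_{L^{2(d+2)/d}}\lesssim_\epsilon R^\epsilon\|w\|_{X^{0,2/3}}$. Interpolation with $L^2$ gives $\|P_Qw\|_{L^{q_0}}\lesssim_\epsilon R^\epsilon\|w\|_{X^{0,1/3}}$, where $2/q_0+1/q=1$. Decompose $V$ dyadically and $w$ into cubes. By duality,
\begin{equation}\label{pot}
\|Vw\|_\cY+\|V\bar w\|_\cY\lesssim_\epsilon\|V\|_{L^q}^{1-\epsilon}\|V\|_{L^q_tW^{1,q}_x}^\epsilon\|w\|_\cX.
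\end{equation}

Let $\lambda=\eta\log N$ with $\eta>0$ small. Split the potentials in $\mathcal L$ by a smooth cutoff in $|u_0|^2/\lambda$. The first part is $O(\lambda)$ pointwise. On $\mathcal C$ the second part is $O(e^{-c\lambda}\log N)$ in $L^q$ and $O(N^C)$ in $L^q_tW^{1,q}_x$. By \eqref{pot} it maps $\cX$ to $\cY$ with norm $O(e^{-c\lambda/2})$.

On an interval of length $\tau$, Gronwall's inequality in $L^2$ solves the equation with the first part only, from $L^2\times\cY$ to $\cX$, with norm $O(\lambda^2e^{C\lambda\tau})$. Fix $\tau$ with $C\tau<c/4$. A Neumann series then absorbs the second part. Iterating over $O(1/\tau)$ intervals gives $\|\mathsf S\|\lesssim N^{C'\eta}$, with $C'$ independent of $\eta$. Thus $\|\mathsf S\|_{\cY\to\cX}\prec1$.

\step2 \emph{The error.} From \eqref{lim},
\[
\rho\mathcal E=2(|v|^2-b)\psi Z+v^2\bar\psi\bar Z+2|\psi|^2v(|Z|^2-1)+\bar v\psi^2Z^2+|\psi|^2\psi(|Z|^2-2)Z.
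\]
Each term is a smooth coefficient times a Wick monomial. Extend the coefficient periodically in time and expand it in modes $e^{i(\mu t+m\cdot x)}$. Before conditioning, one mode contributes a second moment in $\cY$ bounded by a constant times
\[
\sum_{n_1,n_2,\dots}\Big(\prod_iz_{n_i}^2\Big)\Big\la\mu+m_1^2+\Big|m'+\sum_i\pm n_i\Big|^2-\sum_i\pm|n_i|^2\Big\ra^{-2/3}.
\]
The bracket contains a nonconstant polynomial in $n_1$, unless $n_1$ has the sign $+$ and $m'+\sum_{i\ge2}\pm n_i=0$. This exception does not occur in the first term, where $m'\ne0$. In the other terms it has weight $O(N^{-d'})$. Each level set of a nonconstant polynomial of degree at most two has weight at most $N^{-1+o(1)}$. So the sum is at most $N^{-2/3+o(1)}$. Equivalence of moments on a Gaussian chaos gives $\|\mathcal E\|_\cY\prec N^{-1/3}$.

\step3 \emph{A class of random fields.} Call $G(t,x;\xi,g)$ equivariant if translating $x'$ by $y$ has the same effect as translating both $\xi$ and $Z$ by $y$. Let $\partial$ stand for the derivatives $\partial_{x_1}$, $\nabla_\xi$ and $N^{-1}\nabla_{x'}$, and let $D$ be the derivative in $g$. Call an equivariant $G$ \emph{admissible in $\cX$} if
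\begin{equation}\label{adm}
\|\partial^\gamma G\|_\cX\prec1,\qquad\|D\partial^\gamma G\|_{\ell^2\to\cX}\prec N^{-d'/2}\qquad\text{for all }\gamma.
\end{equation}
Admissibility in $\cY$ is defined in the same way. The field $u_0$ is admissible in $\cX$.

Suppose that an equivariant $G$ satisfies \eqref{adm} with $N^{\mu-d'/2}$ in the second bound, where $\mu\ge0$. We claim that
\begin{equation}\label{emb}
\|\partial^\gamma G\|_{L^s_{t,x}}\prec N^\mu\qquad\text{for all }\gamma\text{ and }s<\infty.
\end{equation}
It suffices to take $\gamma=0$. Equivariance gives $\nabla_{x'}\E_gG=\E_g\nabla_\xi G$. So $\|\E_gG\|_{L^\infty}\prec1$ by Sobolev embedding. The rescaled Sobolev inequality
\begin{equation}\label{sob}
\|G\|_{L^\infty_x}\lesssim N^{d'/2}\sum_{|\gamma|\le d}\|\partial^\gamma G\|_{L^2_x},
\end{equation}
applied to $DG$, gives $\sup_{t,x}|DG(t,x)|\prec N^\mu$. The Poincar\'e inequality at each $(t,x,\xi)$ proves \eqref{emb}.

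By \eqref{emb} and \eqref{pot}, a product of three fields admissible in $\cX$, or of their conjugates, is admissible in $\cY$. In particular $\mathcal E$ is admissible in $\cY$.

Now let $G$ be admissible in $\cY$. We show that $w=\mathsf SG$ is admissible in $\cX$. Differentiating the equation gives $\|\partial^\gamma w\|_\cX\prec1$, by induction on $\gamma$. Let $\mu\ge0$ be the least exponent for which $w$ satisfies \eqref{emb}; it is finite by \eqref{sob}. Interpolation with $L^2$ gives $\|\partial^\gamma w\|_{L^{2q}}\prec N^{(1-1/q)\mu}$. In the equation for $D\partial^\gamma w$, the terms in which $D$ falls on $\mathcal L$ have the form $\partial^{\gamma_1}u_0\,\partial^{\gamma_2}w\,D\partial^{\gamma_3}u_0$, up to conjugation. So \eqref{pot} and induction give
\[
\|D\partial^\gamma w\|_{\ell^2\to\cX}\prec N^{(1-1/q)\mu-d'/2}.
\]
By \eqref{emb}, $\mu\le(1-1/q)\mu$. Hence $\mu=0$, as required.

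\step4 \emph{Iteration.} Let $w_0=0$ and $w_{i+1}=\mathsf S(\mathcal E+\mathcal Q(w_i))$. Each $w_i$ is admissible in $\cX$. If $\|w_i\|_\cX\prec N^{-1/3}$, then interpolation with \eqref{emb} gives $\|w_i\|_{L^{2q}}\prec N^{-c}$, where $c=1/(3q)$. By \eqref{pot} and induction,
\[
\|w_i\|_\cX\prec N^{-1/3},\qquad\|\mathcal Q(w_i)-\mathcal Q(w_{i-1})\|_\cY\prec N^{-ci}.
\]
The remainder $e=w-w_i$ should solve
\[
e=\mathsf S\big[\mathcal Q(w_i)-\mathcal Q(w_{i-1})\big]+\mathsf S\big[\mathcal Q(w_i+e)-\mathcal Q(w_i)\big].
\]
Use the norms $\sum_{|\gamma|\le d}N^{-2|\gamma|}\|\partial_x^\gamma\cdot\|$ built on $\cX$ and $\cY$. A derivative that falls on a potential now gains $N^{-1}$. Thus we still have $\|\mathsf S\|\prec1$, and the part linear in $e$ has norm $\prec N^{-c}$. The first term is $\prec N^{-ci/2}$, by interpolation with \eqref{adm}. Since $H^d$ is an algebra, the quadratic and cubic parts have norm $\prec N^C$, with $C$ independent of $i$. Fix $i$ large. With probability tending to $1$, the contraction principle gives a solution $e\in C_tH^d$ with $\|e\|_\cX\le N^{-1}$.
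\end{proof}

\subsection{The limit system}
In the defocusing case we let $\psi$ flow just below its speed of sound. This amplifies its response to $b$. Write $\tilde b=b-\int b$, and let $b_0=\int|f|^2dx'$.

\begin{lem}\label{defoc}
Let $\rho=1$, $\lambda>1$, $\kappa=\lambda/(\lambda-1)$ and $M=\kappa a^2$. Fix $s>0$ and put $t=s/\lambda$. If $\lambda$ is large, and then $a$ is large, \eqref{lim} has a smooth solution on $[0,t]$. Moreover
\[
\lim_{\lambda\to\infty}\lim_{a\to\infty}e^{2iMt}v(t)=fe^{2is\tilde b_0}\quad\text{in }L^2.
\]
\end{lem}
\begin{proof}
Consider
\begin{equation}\label{eff}
iv_t+\Delta v=(|v|^2-2\lambda\tilde b)v,\qquad v(0)=f.
\end{equation}
In the time variable $s=\lambda t$, the function $fe^{2is\tilde b_0}$ solves this up to $O(1/\lambda)$ in $H^d$. By Gronwall's inequality, for large $\lambda$ equation \eqref{eff} has a smooth solution $v_\infty$ on $[0,t]$, and $v_\infty(t)\to fe^{2is\tilde b_0}$ as $\lambda\to\infty$.

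Fix $\lambda$ and replace $v$ by $e^{2iMt}v$. Put $n=|\psi|^2$ and $P=n-M$, so that $iv_t+\Delta v=(|v|^2+2P)v$. Choose $\epsilon>0$ with $(1-\epsilon)\kappa>1$. Work on the maximal interval $[0,t_a]\subset[0,t]$ on which $|v|\le\|v_\infty\|_{L^\infty}+1$ and $|P|\le\epsilon M$. There we can write $\psi=\sqrt ne^{i(ax_1+\vartheta)}$ with $\vartheta$ periodic. Put $Q=a\vartheta_{x_1}$. The conservation laws show that
\[
\int|\nabla v|^2+\tfrac12|v|^4+(\partial_{x_1}\sqrt n)^2+\frac n{a^2}Q^2+2PQ+P^2+2Pb
\]
is constant in time and independent of $a$. The quadratic form in $(P,Q)$ is uniformly positive. So $P$, $Q$, $\partial_{x_1}\sqrt n$ and $\nabla v$ are bounded in $L^2$, uniformly in $a$. In particular $\sqrt n-\sqrt M=O(1)$, and $P=O(a)=o(M)$ pointwise.

Since $P$ is real and independent of $x'$, energy estimates bound $v$ in $L^2_{x_1}H^m_{x'}$ for every $m$. By interpolation $v$ is bounded in $H^{3/4}_{x_1}H^d_{x'}$, which embeds compactly in $C(\T^d)$. Also $v_t$ is bounded in $H^{-1}$. Along a subsequence, $t_a$ converges, $v$ converges uniformly, and $P,Q$ converge weakly. The equation for $\psi$ reads
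\[
\frac{P_t}{2a}+\partial_{x_1}\Big(P+\frac n{a^2}Q\Big)=0,\qquad
\frac{Q_t}{2a}+\partial_{x_1}\Big(Q+P+b+\frac{Q^2}{2a^2}-\frac{\partial_{x_1}^2\sqrt n}{2\sqrt n}\Big)=0.
\]
The bounds above show that the last two fractions tend to $0$ as distributions. Since $P$ and $Q$ have mean zero, the limits satisfy $P+\kappa Q=0$ and $Q+P+\tilde b=0$. That is, $P=-\lambda\tilde b$.

The limit of $v$ is thus a bounded solution of \eqref{eff}, and it equals $v_\infty$ by an $L^2$ estimate. By equicontinuity, $\sup_{[0,t_a]}\|v-v_\infty\|_{L^\infty}\to0$. Neither constraint defining $t_a$ is then attained, so $t_a=t$ for large $a$.
\end{proof}

In the focusing case we use modulational instability. We pass from linear to nonlinear growth in the standard way, as in \cite{GS}.

\begin{lem}\label{foc}
Let $\rho=-1$. Let $f^0$ be a trigonometric polynomial whose only nonzero mode with $x'$-frequency $n_0$ is $(0,n_0)$, and let $z\in\mathbb C\setminus\{0\}$. For large integers $L$ take
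\[
a=0,\qquad M=L^2/2,\qquad f=f^0+zL^{-d}e^{i(Lx_1+n_0\cdot x')}.
\]
There are times $t_L\to0$ such that \eqref{lim} has a smooth solution on $[0,t_L]$ and $\limsup_L|\hat v(t_L,k)|\le\theta_0|\hat f^0(k)|$ for all $k$. Here $\theta_0<1$ is an absolute constant.
\end{lem}
\begin{proof}
Put $s=Mt$ and $\psi=\sqrt Me^{2is}(1+w)$, and replace $v$ by $e^{-2is}v$. Then
\[
w_s=Bw+Q(w)+\tfrac{2i}Mb(1+w),\qquad v_s=\tfrac iM(\Delta v+|v|^2v)+2i(|1+w|^2-1)v.
\]
Here $Bw=\frac iMw_{x_1x_1}+4i\,\mathrm{Re}\,w$, and $Q$ is a fixed polynomial vanishing to second order. Unmarked norms and $O$-terms refer to the Wiener algebra $\mathcal F\ell^1$.

At frequency $m$, the operator $B$ acts on $(\mathrm{Re}\,w,\mathrm{Im}\,w)$ by $\left(\begin{smallmatrix}0&\omega\\4-\omega&0\end{smallmatrix}\right)$, where $\omega=m^2/M$. Its exponential is bounded by $Ce^{2s}$, and also by $C(1+s)e^{3|m|s/L}$. At $m=\pm L$ the eigenvalues are $\pm2$, with eigenvectors $1\pm i$.

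Let $(v^0,w^0)$ be the solution with $z=0$. A bootstrap in the Wiener algebra with weight $e^{(1-3s/L)|k_1|}$ gives $\|w^0\|+\|v^0-f^0\|\lesssim L^{-2}(1+s)^3\lesssim L^{-1}$ for $s=O(\log L)$.

Put
\[
z_L=zL^{-d}\overline{\hat f^0(0,n_0)},\qquad b^*=2\,\mathrm{Re}\big(z_Le^{i(Lx_1-2s)}\big),\qquad E(s)=|z_L|e^{2s}/M.
\]
Define $s_L\sim\log L$ by $E(s_L)=\epsilon_0$, a small absolute constant. Let $w^*$ solve $w^*_s=Bw^*+Q(w^*)+\frac{2i}Mb^*$ with zero data. It has period $2\pi/L$. For $s\le s_L$, Duhamel's formula gives, with absolute constants and some phase $\varphi$,
\begin{equation}\label{wstar}
w^*=\tfrac{1+i}{\sqrt2}E\cos(Lx_1+\varphi)+O(E^2+Ee^{-2s}).
\end{equation}

Let $e=w-w^0-w^*$. As long as $\|e\|\le E$ and $s\le s_L$, Gronwall's inequality gives
\[
v-v^0=zL^{-d}e^{i(Lx_1+n_0\cdot x'-2s)}+O(E+L^{-d-1/2}).
\]
Hence $b-\int|v^0|^2dx'=b^*+O(E+L^{-d-1/2})$, and $e_s=Be+O(E\|e\|+L^{-1/2}E)$. Therefore $\|e\|\lesssim sL^{-1/2}E$. This closes the bootstrap, and $\|w-w^*\|\to0$ on $[0,s_L]$.

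Conservation of energy gives $\|w_{x_1}\|_{L^2}\lesssim L$. So $R=v-f^0(1+w)$ solves $R_s=\frac iM\Delta R+2i(|1+w|^2-1)R$ up to an error $O(1/L)$ in $L^2$. Thus $\|R(s_L)\|_{L^2}\to0$. By periodicity of $w^*$,
\[
\hat v(s_L,k)=\hat f^0(k)\int(1+w^*(s_L))+o(1).
\]
Finally $\|1+w\|_{L^2}=1$, while \eqref{wstar} gives $|\widehat{w^*}(s_L,L)|\ge\epsilon_0/4$. Take $t_L=s_L/M$ and $\theta_0^2=1-\epsilon_0^2/16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ill}]
Fix $j\ge1$, and let $f_j=\sum_{|k|\le j}c_kg_ke^{ik\cdot x}$.

If $\rho=1$, take $f=f_j$. Almost surely $b_0$ is a nonconstant trigonometric polynomial, so $fe^{2is\tilde b_0}\rightharpoonup0$ as $s\to\infty$. We choose $s$, $\lambda$ and $a$ in Lemma \ref{defoc} successively large.

If $\rho=-1$, fix $n_0$ with $|n_0|>j$, and let $f^0$ be $f_j$ plus the mode $(0,n_0)$ of $\phi^\omega$. Use Lemma \ref{foc} with $z=g_{(L,n_0)}$ and $L$ large. The law of $(f^0,z)$ does not depend on $L$, and $L^{-d}\le c_{(L,n_0)}$.

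In both cases we obtain deterministic parameters with the following property. With probability at least $1-j^{-2}$, the system \eqref{lim} has a smooth solution up to a time $t_j\le1/j$, depending only on $f$, and
\[
|\hat v(t_j,k)|\le\theta_0|c_kg_k|+1/j\qquad(|k|\le j).
\]
On the exceptional event put $t_j=1/j$.

For large $N$ the field $Z$ is independent of $f$, and $\psi Z$ has no frequencies with $|k|\le j$. Apply Proposition \ref{hartree} conditionally on $f$, and use dominated convergence. For some $N$, with probability at least $1-2j^{-2}$, the solution with data $f+\sqrt Me^{iax_1}Z(0)$ exists up to time $t_j$ and satisfies the last inequality with $2/j$ in place of $1/j$.

By \eqref{mult}, these data come from a deterministic, finitely supported multiplier $m^j$ with values in $[0,1]$ that equals $1$ for $|k|\le j$. The Borel--Cantelli lemma gives the stated limit. Since $\widehat{u^j}(0,0)=c_0g_0\ne0$, no subsequence of $|\widehat{u^j}(\cdot,0)|$ is equicontinuous at $t=0$. This proves the last assertion.
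\end{proof}

\end{document}
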